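\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\begin{document}
\title{Subconvexity for $GL(3)\times GL(2)$ twists to an arbitrary modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of $GL(3)$ and $GL(2)$ over $\Q$, of any level. We prove that
\[
L\left(\tfrac12,\pi\times\sigma\times\chi\right)\ll_{\pi,\sigma,\epsilon}q^{\frac32-\frac16+\epsilon}
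\]
for every $q$ and every primitive character $\chi$ modulo $q$. For $\pi$ of level one, the bound is also uniform over holomorphic newforms of fixed weight whose level divides $q$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of $GL(3)$ and $GL(2)$ over $\Q$, and let $\chi$ be a primitive Dirichlet character modulo $q$. For forms of level one, the twisted Rankin--Selberg $L$-function is
\[
L(s,\pi\times\sigma\times\chi)=\sum_{r,n\ge1}\frac{\lambda_\pi(r,n)\lambda_\sigma(n)\chi(nr^2)}{(nr^2)^s},\qquad \Re s>1.
\]
For any level it is entire and has conductor $O(q^6)$, so convexity bounds its central value by $q^{3/2+\epsilon}$. Sharma \cite{Sh} lowered the exponent to $3/2-1/16$ for prime $q$ and forms of level one. We increase the saving to $1/6$ and remove both restrictions.

\begin{theorem}\label{main}
For every $q\ge1$ and every primitive character $\chi$ modulo $q$,
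\[
L\left(\tfrac12,\pi\times\sigma\times\chi\right)\ll_{\pi,\sigma,\epsilon}q^{4/3+\epsilon}.
\]
\end{theorem}

The modulus may share factors with the levels. The proof uses very little about $\sigma$, which can therefore vary with $q$.

\begin{theorem}\label{second}
Let $\pi$ be a Hecke--Maass cusp form for $SL(3,\Z)$ and $\chi$ a primitive character modulo $q$. For every holomorphic newform $f$ of weight $k_0$, trivial nebentypus and level dividing $q$,
\[
L\left(\tfrac12,\pi\times f\times\chi\right)\ll_{\pi,k_0,\epsilon}q^{4/3+\epsilon}.
\]
\end{theorem}

We review the earlier work. Blomer \cite{Bl} obtained the exponent $5/4$ for self-dual $\pi$ and quadratic $\chi$ of prime modulus. His argument needs non-negative central values, and in that case it is stronger than ours. For general $\pi$ the known bounds come from Munshi's delta method \cite{Mu}. Sharma's theorem was extended, with the same saving, to trace functions by Lin, Michel and Sawin \cite{LMS} and to a hybrid bound by Huang and Xu \cite{HX}. Kumar, Mallesham and Singh \cite{KMS} reached $27/20$ for powers of a fixed prime, and Sun and Yu \cite{SY} treated certain composite moduli. In the $GL(2)$ spectral aspect, Han \cite{Han} recently reached $9/7$ by estimating the off-diagonal as a bilinear form in the $GL(2)$ coefficients. Our bound for an operator norm plays a similar part.

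Instead of the delta method, we write the $L$-value as a period and bound an amplified second moment over $GL(3)$ forms of level $q$. For $GL(2)\times GL(1)$ this plan goes back to Bykovskii; see \cite{BH,FKM}. In higher rank, amplified relative trace formulas were used by Nelson \cite{Ne}, Marshall \cite{Ma}, Hu and Nelson \cite{HN} and Yang \cite{Ya}. At prime powers we use the decomposition into microlocalized vectors and the notion of stability from \cite{NV,HN}. Our test vectors come from the generalized Birch lemma \cite{KaMS,Ja}, and the truncation of the period is in the style of \cite{MV}. At primes we meet the character sum of Sawin's appendix to \cite{Sh}, and we extend his argument.

The new ingredient is Proposition \ref{local}, an estimate for a local operator that is sharp on average and holds at every prime power. The exponent $4/3$ is what results when the off-diagonal terms are then added in absolute value. A further saving of $q^{1/2}$ there would suggest $5/4$, but we have not been able to prove this. Nor do we treat Eisenstein $\sigma$ or the $t$-aspect.

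\section{The set up}
Let $G=GL_3$, and embed $H=GL_2$ as the upper left block. Let $e$ be the third standard basis vector, $e^*$ its transpose, and $E=ee^*$. Write $[H]=H(\Q)\backslash H(\mathbb A)$, and let $U\subset H$ be the upper unipotent group. We assume that $q$ is large and put
\[
L=q^{1/3}.
\]
\begin{remark}[Notation]
Implied constants may depend on $\pi,\sigma,\epsilon$, and $X\lesssim X'$ means $X\ll q^\epsilon X'$. At a prime $p\mid q$ we write $Q=p^n\,\|\,q$. A bounded loss at each such prime costs $q^\epsilon$ in all.
\end{remark}

We view $\chi$ as an idele class character. Twisting $\pi$ and $\sigma$ in opposite directions, we make the central character $\omega_\pi$ trivial on $\R_{>0}$. Absorbing a factor of $\chi$ of bounded conductor into $\sigma$, we may assume that for every $p\mid q$
\begin{equation}\label{cond}
\text{the conductors of $\pi_p,\sigma_p$ divide $Q$, and those of $\omega_{\pi_p},\omega_{\sigma_p}$ divide $p^{\lfloor n/2\rfloor}$.}
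\end{equation}
The inverse roots of $L(s,\pi_p)$ and $L(s,\sigma_p)$ are at most $p^{5/14}$ and $p^{7/64}$ in modulus \cite{KS,BB}. Since $5/14+7/64<1/2$, we may replace the $L$-function by $L^\flat(s)$, its Euler product over the primes where all the data are unramified.

\subsection{The period}
Let $\psi$ be the standard additive character. We use Whittaker models for $\psi$ on $\pi$ and for $\bar\psi$ on $\sigma$. For $p\mid q$ let $W\in\pi_p$ and $W'\in\sigma_p$ be the newvectors with $W(1)=W'(1)=1$. Put
\[
t=\diag(Q^2,Q)\in H,\qquad
\xi=\begin{pmatrix}0&1&1\\1&0&1\\0&0&1\end{pmatrix},\qquad
W^\sharp=Q\int_{Q\Z_p}\pi(n_{13}(x)t)W\,dx,
\]
where $n_{13}(x)$ is the elementary matrix. Let $\mathcal I\subset G(\Z_p)$ consist of the matrices that are lower triangular modulo $Q$. It has the character $\nu(g)=\omega_\pi(g_{33})$.

\begin{lemma}\label{birch}
The vector $W^\sharp$ transforms under $\mathcal I$ by $\nu$, and $\|W^\sharp\|^2\ll Q^{-1}\|W\|^2$. Moreover, for some $c$ with $|c|\asymp1$,
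\[
\int_{U\backslash H(\Q_p)}W^\sharp(h\xi)W'(ht)\chi(\det h)|\det h|^{s-1/2}\,dh=c\,Q^{-5/2+3(s-1/2)}.
\]
\end{lemma}
\begin{proof}
The vector $\pi(t)W$ transforms by $\nu$ under $\{g\in\mathcal I:Q^2\mid g_{13}\}$, and the $n_{13}(x)$ represent the cosets of this subgroup. This gives the first claim.

In the Kirillov model, $\|W^\sharp\|^2$ is the integral of $|W(h)|^2$ over $h_{21}\in Q\Z_p$. By Shintani's formula and its ramified version \cite{Mat}, $W(\diag(p^{a+b},p^b))$ vanishes unless $a,b\ge0$. It then equals $p^{-a-b}s_{a+b,b,0}$, where $s$ is the Schur polynomial in the inverse roots. Hence
\[
\|W^\sharp\|^2\ll Q^{-1}\sum_{a,b\ge0}p^{-a-b}|s_{a+b,b,0}|^2\ll Q^{-1},
\]
because at most one inverse root of a unitary generic $\pi_p$ exceeds $1$ in modulus.

Let $w\in H$ interchange the two coordinates. Then
\[
W(h\xi n_{13}(x)t)=\psi(h_{21}+(1+x)h_{22})W(hwt).
\]
Write $h=\left(\begin{smallmatrix}x_0x_1&0\\x_1&x_2\end{smallmatrix}\right)$, so that $dh\asymp|x_0|^{-1}d^\times x_0\,d^\times x_1\,d^\times x_2$. Integration over the unit parts of $x_1,x_2$ gives two Gauss sums of conductor $Q$, and forces $|x_1|=|x_2|=Q$. For such $h$,
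\[
W(hwt)W'(ht)=\psi(x_0)\,\omega_\sigma(Qx_2)\,(WW')(\diag(Qx_0,1)).
\]
A third Gauss sum now forces $|x_0|=Q$. Each Gauss integral has size $\asymp Q^{-1/2}$, and $|\det h|=Q^3$.
\end{proof}

At infinity and at the ramified primes not dividing $q$, fix $W'$ with $W'(1)\ne0$. Choose $W$ so that $W|_H$ is a bump function supported near $1$ modulo $U$; at infinity this is possible by \cite{Jac}. These local zeta integrals are entire, independent of $\chi$, and nonzero at $1/2$. Their product decays rapidly in vertical strips. At all other primes take spherical vectors.

Let $\varphi\in\pi$ and $f\in\sigma$ be the resulting cusp forms, with $W^\sharp$ and $W'$ at $p\mid q$. Regard $t$ and $\xi$ as adelic elements, trivial away from $q$, and put $F(h)=f(ht)\chi(\det h)$. The form $f$ belongs to a finite set, and $\|\varphi\|^2\lesssim q^{-1}$. For a smooth dyadic partition of unity $V$, set
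\[
F_N(h)=F(h)V(|\det h|/N),\qquad S(N)=\int_{[H]}\varphi(h\xi)F_N(h)\,dh.
\]

\begin{lemma}\label{afe}
We have
\[
L\left(\tfrac12,\pi\times\sigma\times\chi\right)\lesssim q^{5/2}\sup_{1/L\le N\le L}|S(N)|+q^{3/2}L^{-1/2}.
\]
\end{lemma}
\begin{proof}
By Rankin--Selberg unfolding and Lemma \ref{birch},
\[
\int_{[H]}\varphi(h\xi)F(h)|\det h|^{s-1/2}dh=c_\chi Z(s)\,q^{-5/2+3(s-1/2)}L^\flat(s).
\]
Here $|c_\chi|=q^{o(1)}$, and $Z$ is the product of the fixed local integrals. By convexity, the right side is $\lesssim q^{-1}(1+|s|)^{-2}$ for $0\le\Re s\le1$. Mellin inversion gives $S(N)\lesssim q^{-1}\min(N,1/N)^{1/2}$. Take $s=1/2$ and use this bound for $N\notin[1/L,L]$.
\end{proof}

\subsection{The amplifier}
The letters $l,l'$ denote primes in $[L,2L]$ that do not divide $q$. The Hecke operator $T_l$ attached to $\diag(l,1,1)$ acts on $\varphi$ by $l\lambda_\pi(l)$. We have
\begin{equation}\label{pnt}
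L^{1-\epsilon}\ll\sum_l|\lambda_\pi(l)|^2\ll L,\qquad\sum_l|\lambda_\sigma(l)|^2\ll L.
\end{equation}
The upper bounds are the Rankin--Selberg estimates. The lower bound is the prime number theorem for $\pi\times\tilde\pi$ \cite[Lemma 5.1]{LWY}. Higher prime powers are negligible there by Hypothesis H for $GL(3)$ \cite{RS}, and the omitted primes contribute $O(L^{5/7})$. Thus $\mathcal T=\sum_l\overline{\lambda_\pi(l)}T_l$ acts on $\varphi$ by a scalar $\gg L^{2-\epsilon}$.

\section{Sketch of the proof}
Suppose that $N=1$. After amplification, Cauchy's inequality removes $\varphi$. It leaves a sum over about $L^6$ rational matrices $\gamma$, with terms $\langle\phi_1,\Phi(\gamma)\phi_2\rangle$. The vectors $\phi_i$ are built from $f$ and have norm about $1$. The operator $\Phi(\gamma)$ acts on a space of dimension about $q$ and depends only on $\gamma$ modulo $q$.

The block diagonal $\gamma$ contribute $L^3$. For a typical $\gamma$, the Hilbert--Schmidt norm of $\Phi(\gamma)$ is about $q^{-1/2}$, but we show that it behaves like an operator of norm $q^{-1}$. This gives
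\[
\left|L\left(\tfrac12,\pi\times\sigma\times\chi\right)\right|^2\lesssim\frac{q^3}{L^4}\left(L^3+\frac{L^6}q\right),
\]
and the two terms balance at $L=q^{1/3}$.

At a prime, the singular values of $\Phi(\gamma)$ are character sums in four variables, and we prove square root cancellation in them. At a higher prime power they are controlled by the roots of a cubic, and can be large when its discriminant is highly divisible by $p$. The discriminant is linear in $ll'$, and averaging over $l'$ alone removes this loss. We cannot simply average over the product, because $\lambda_\pi(l)$ might be concentrated on a sparse set of primes.

\section{Cauchy and the geometric expansion}
\subsection{Cauchy's inequality}
By the Dixmier--Malliavin theorem, the archimedean vector is a finite sum of vectors $\pi(k_i)W_i$, with $k_i\in C_c^\infty(SL_3(\R))$ supported in a small neighbourhood of $1$. It suffices to treat one term.

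On $L^2(G(\Q)\R_{>0}\backslash G(\mathbb A))$, let $\mathcal R$ be the composite of convolution by $k_i$, the amplifier $\mathcal T$, and the following projections. At $p\mid q$ we project to the $(\mathcal I,\nu)$-equivariant vectors. At the other primes we project to the vectors fixed by a subgroup of $G(\Z_p)$ that fixes $\varphi$; this subgroup is $G(\Z_p)$ at unramified primes and has bounded index otherwise. If $\mathbf k$ is the test function of $\mathcal R\mathcal R^*$, then Cauchy's inequality gives
\begin{equation}\label{cauchy}
|S(N)|^2\lesssim\frac{\Omega}{qL^4},\qquad
\Omega=\iint_{[H]^2}F_N(h_1)\overline{F_N(h_2)}\sum_{\gamma\in G(\Q)}\mathbf k(\xi^{-1}h_1^{-1}\gamma h_2\xi)\,dh_1\,dh_2.
\end{equation}
Everything converges because $f$ decays rapidly.

We represent $[H]$ by $\mathcal D\times H(\widehat\Z)$, where $\mathcal D$ is the usual fundamental domain for $H(\Z)\backslash H(\R)$. The term $T_lT_{l'}^*$ contributes the matrices
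\[
\gamma\in\mathcal M(l,l')=G(\Z)\diag(l,1,1/l')G(\Z).
\]
When $l=l'$, it also contributes $G(\Z)$ with multiplicity $l^2+l+1$.

\subsection{The local operators}
Fix $Q=p^n\,\|\,q$. Let $\Pi$ be the unitary representation of $G(\Z/Q)$ induced from the character $\nu$ of the lower triangular group. Let $\delta$ be the unit vector supported on that group. Define $\rho$ and $\delta'$ in the same way for $H(\Z/Q)$, with the character $\bar\omega_\sigma(g_{22})\bar\chi(\det g)$. Put
\[
\iota\phi=Q^{-3/2}\sum_{g\in H(\Z/Q)}\langle\phi,\rho(g)\delta'\rangle\,\Pi(g\xi)\delta,\qquad\Phi(\gamma)=\iota^*\Pi(\gamma)\iota.
\]
The map $\iota:\rho\to\Pi$ is $H$-equivariant. The vector $\Pi(\xi)\delta$ is supported on the flag with point $(1,1,1)^t$ and line $(0,1,-1)$, and $\delta'$ on the point $(0,1,0)^t$. Their joint stabilizer in $H$ is trivial, so
\begin{equation}\label{HS}
\|\iota\|_{HS}^2=Q^{-3}|H(\Z/Q)|.
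\end{equation}
We use the same letters for the tensor products over $p\mid q$.

For $h\in H(\R)\times\prod_{p\nmid q}H(\Z_p)$ set
\[
\phi(h)=q^{-1/2}\sum_gF_N(hg)\rho(g)\delta',
\]
where $g$ runs over $H(\Z/q)$ modulo the lower triangular group. At $p\mid q$ we have $\mathbf k_p(g)=[G(\Z_p):\mathcal I]\langle\delta,\Pi(g)\delta\rangle$ on $G(\Z_p)$. So integration over the components at $q$ in \eqref{cauchy} produces
\begin{equation}\label{term}
c_q\langle\phi(h_1),\Phi(\gamma)\phi(h_2)\rangle,\qquad 0<c_q\lesssim q^{-1}.
\end{equation}

Let $Y=Y(h)\gg1$ be the height of the lattice $\Z^2h_\infty$, that is, its covolume divided by the square of its minimum. The point $hgt$ has height at least $Y/q$, so $\|\phi(h)\|\lesssim(1+Y/q)^{-1}$. The measure in the cusp is $dY/Y^2$, and therefore
\begin{equation}\label{mass}
\int_{h_\infty\in\mathcal D}\|\phi(h)\|^2\,Y^{1+\epsilon}\,dh\ll q^{2\epsilon}.
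\end{equation}

\subsection{Parametrizing the matrices}
Write
\[
E'=\gamma^{-1}E\gamma=\frac{e'e'^*}{\Delta},\qquad e'=\binom{\bb}{a},\quad e'^*=(\cc,d),\quad\Delta=\cc\bb+ad>0,
\]
with $e',e'^*$ primitive integer vectors.

\begin{lemma}\label{param}
Let $\gamma\in\mathcal M(l,l')$. Then $\Delta\mid ll'$, and a given $E'$ arises from $O(ll'/\Delta)$ cosets $H(\Z)\gamma$. If $\gamma$ contributes to $\Omega$ and $h$ is the real component of $h_2$, then for some $A,D\in\{1,L\}$
\begin{equation}\label{sizes}
|a|\asymp A,\quad|d|\asymp D,\quad\Delta\asymp AD,\quad|h^{-1}\bb|\ll A,\quad|\cc h|\ll D.
\end{equation}
\end{lemma}
\begin{proof}
The matrices $l\gamma^{-1}$ and $l'\gamma$ are integral. Hence $l\gamma^{-1}e=n_1e'$ and $l'e^*\gamma=n_2e'^*$, with integers satisfying $n_1n_2\Delta=ll'$. The coset is determined by $n_1$ and the lattice spanned by the first two columns of $l\gamma^{-1}$. That lattice lies between $ll'(1-E')\Z^3$ and $\Z^3\cap\ker e'^*$. The quotient of these is $\Z/ll'\times\Z/(ll'/\Delta)$, which has $O(ll'/\Delta)$ subgroups.

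At infinity, $h_1^{-1}\gamma h_2$ is a scalar times a matrix close to $1$. The scalar is $\asymp1$, since $|\det h_1|\asymp|\det h_2|$ and $|\det\gamma|\asymp1$. Reading off the last row of this matrix and the last column of its inverse gives \eqref{sizes}, with $A\asymp L/|n_1|$ and $D\asymp L/|n_2|$.
\end{proof}

The same argument applies to $\gamma\in G(\Z)$, with $\Delta=A=D=1$ and $O(1)$ cosets. So the total weight of $E'$ is $O(\mathfrak w(\Delta))$, where
\begin{equation}\label{weights}
\mathfrak w(\Delta)=\frac{L^2}{\Delta}\sum_{l,l':\ \Delta\mid ll'}|\lambda_\pi(l)\lambda_\pi(l')|,\qquad\sum_{\Delta\asymp X}\mathfrak w(\Delta)\ll\frac{L^4}X.
\end{equation}

\subsection{The local estimate}
Fix $Q=p^n\,\|\,q$, and note that $p\nmid\Delta$. A \emph{cell} is a set of triples $(\bb,\cc,\Delta)$ with $\bb,\cc\ne0$, defined by three conditions involving powers $r,m_1,m_2$ of $p$:
\begin{itemize}
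\item[(C1)] $r$ divides $\gcd(\bb)\gcd(\cc)$;
\item[(C2)] the directions of $\bb$ and $\cc$ lie in a given subset of $\mathbb P^1(\Z/m_1)^2$, both of whose projections have fibres of size $O(1)$;
\item[(C3)] $\Delta$ lies in one of $O(1)$ classes modulo $m_2$ determined by $\bb,\cc$.
\end{itemize}
A cell carries weights $w_1,w_2\ge1$ that satisfy
\begin{equation}\label{cell}
w_1\le r^2m_1,\qquad w_1w_2\le rQ^{2/3},\qquad w_2\le m_2,\qquad w_2\le Q^{3/10}.
\end{equation}
For $n=1$ we allow one \emph{exceptional} cell, with $r=m_1=w_1=1$, $m_2=p^2$ and $w_2=p^{1/2}$. It violates only the last inequality.

\begin{proposition}\label{local}
\textup{(i)} We always have $\|\Phi(\gamma)\|\ll1$.

\textup{(ii)} If $\bb=0$, then $\|\Phi(\gamma)\|\ll(\cc,Q)^2/Q$. The same holds with $\bb$ and $\cc$ interchanged.

\textup{(iii)} There are an orthogonal decomposition $\rho=\bigoplus_\theta\rho_\theta$, and numbers $\Psi_\theta(\gamma)\ge0$ depending only on $\theta$ and $E'$, such that
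\[
|\langle\phi',\Phi(\gamma)\phi\rangle|^2\ll Q^{-2}\sum_\theta\Psi_\theta(\gamma^{-1})\|\phi'_\theta\|^2\ \sum_\theta\Psi_\theta(\gamma)\|\phi_\theta\|^2.
\]
For each $\theta$ there are $O(n^4)$ cells such that $\Psi_\theta\ll\sum w_1w_2\mathbf 1_{\rm cell}$ whenever $\bb,\cc\ne0$. The exceptional cell is needed only when $p\mid(a,d)$.
\end{proposition}
The next two sections prove this. Constants in them are absolute.

\section{The local operator at a prime}
Let $n=1$. We work over $\F_p$ and scale $e'^*$ so that $\Delta=1$. Here $\chi$ denotes the local character of $\F_p^\times$, and $\chi$ of a quotient is zero if any factor vanishes. We identify vectors and covectors with points and lines of $\mathbb P^2$. For a point $y$ on $e^*$ and a flag $(v,\eta)$ put
\[
\mathcal X_{E,y}(v,\eta)=\chi\left(\frac{\det(v,y,e)\,\eta(e)}{e^*(v)\,\eta(y)}\right).
\]
The triples $(v,\eta,y)$ where this is nonzero form the free $H$-orbit used in \eqref{HS}, and $\mathcal X$ transforms by $\chi\circ\det$. So $p^{-3/2}\mathcal X$ is the matrix of $\iota$, up to a constant sign. Consequently $\|\Phi(\gamma)\|=p^{-3}\|\mathcal C\|$, where
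\[
\mathcal C(y,y')=\sum_{\eta(v)=0}\mathcal X_{E,y}(v,\eta)\overline{\mathcal X_{E',y'}(v,\eta)}\qquad(y\in e^*,\ y'\in e'^*).
\]

\begin{lemma}\label{prime}
We always have $\|\mathcal C\|\ll p^3$. If $\bb,\cc\ne0$, then $\|\mathcal C\|\ll p^{5/2}$. We have $\|\mathcal C\|\ll p^2$ if exactly one of $\bb,\cc$ vanishes, and also if $\cc\bb\ne0$ and $(a,d)\ne(0,0)$.
\end{lemma}
\begin{proof}
The summand factors as $f_1(v)f_2(\eta)$. We often use that $\chi$ of a ratio of independent linear forms sums to zero over $\mathbb P^1$. In particular, all rows and columns of $\mathcal C$ sum to zero. Projective duality exchanges $(v,e,y)$ with $(\eta,e^*,ey)$ and conjugates $\mathcal X$, up to a unimodular factor independent of the flag.

\emph{Step 1: $\bb=0$ or $\cc=0$.} By duality we may assume that $e=e'$ as points. Let $y\ne y'$. For $v$ off the line $yy'$ with $f_1(v)\ne0$, the $\eta$-sum is minus the missing term $\eta=ve$. The total from such $v$ is thus a sum of $\chi(e'^*(v)/e^*(v))$ over the complement of a few lines. It is $O(p)$ if $e^*\ne e'^*$, and $O(p^2)$ otherwise.

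On the line $yy'$, either $f_1$ vanishes identically, or $f_1(sy+y')$ is constant for $s\neq0$ and the $\eta$-sum is a constant times $\chi(s)$. These $v$ contribute nothing. Finally, $\mathcal C(y,y)$ is $O(p^3)$. If $e^*\ne e'^*$ there is just one such entry, and it is $O(p^2)$ by cancellation in $\chi(e'^*(v)/e^*(v))$. This proves the claims in this case.

\emph{Step 2: the generic entries.} From now on $\bb,\cc\ne0$. Let $y_0=e^*\cap e'^*$, and let the line $ee'$ meet $e^*$ in $z$ and $e'^*$ in $z'$. The kernel $\mathcal C$ is invariant under the group $T$ of linear maps fixing $e,e',e^*,e'^*$. This group fixes $y_0,z,z'$. It acts simply transitively on the remaining points of each of $e^*$ and $e'^*$, which we call generic.

Let $y,y'$ be generic, and take $y,y',y_0$ as coordinate points. First suppose that $e,e'\notin yy'$. We can scale the coordinates so that $e\propto(1-\alpha,1,1)$ and $e'\propto(1,1-\alpha',1)$, with $\alpha\alpha'\ne0$. Put $\eta_0=\eta_1+\eta_2+\eta_3$. Up to a unimodular constant,
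\[
f_1=\chi\left(\frac{(v_2-v_3)v_1}{v_2(v_1-v_3)}\right),\qquad
f_2=\chi\left(\frac{\eta_0/\eta_1-\alpha}{\eta_0/\eta_2-\alpha'}\right).
\]
The lines with $\eta_0=0$ contribute $\chi(\alpha/\alpha')\sum_vf_1(v)=p\chi(\alpha/\alpha')$. The other flags with $v_3=0$ contribute $\chi(\alpha/\alpha')$. For the rest, put $A_i=\eta_0/\eta_i$ and $v=(1-tA_1,1-(1-t)A_2,1)$. They contribute
\begin{equation}\label{K}
\begin{split}
\mathcal K(\alpha,\alpha')&=\sum_{t\ne0,1}\chi\left(\frac{1-t}t\right)\mathcal F(\alpha t)\overline{\mathcal F(\alpha'(1-t))},\\
\text{where}\quad\mathcal F(t)&=\sum_{A\ne0}\chi(1-t/A)\chi(1-A).
\end{split}
\end{equation}
By Theorem \ref{app}, these entries are $O(p^{3/2})$.

In each generic row and column, at most two generic entries have $e$ or $e'$ on $yy'$. Say $e\propto(\beta,1,0)$ and $e'\propto(1,\beta',1)$. Up to a unimodular constant the entry is
\[
\sum_{\lambda\ne0}\chi(\beta+1/\lambda)\sum_{v_1}\chi\left(\frac{v_1}{v_1-1}\right)\sum_{v_2}\bar\chi\big(v_2(B-v_2)\big),\qquad B=\lambda(1-v_1)+\beta'.
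\]
For $B\ne0$ the inner sum is $\bar\chi^2(B)$ times a Jacobi sum, and Weil's bound applies to the $v_1$-sum. So the entry is $O(p^2)$.

\emph{Step 3: the bound $p^{5/2}$.} Call the entries with $y\in\{y_0,z\}$ and $y'\in\{y_0,z'\}$ the corners. A non-generic row or column is constant at the generic points and sums to zero. So the non-generic part of $\mathcal C$ has norm bounded by a constant times the largest corner.

The incidence matrix of $\mathbb P^2$ has singular value $p+1$ on constants and $p^{1/2}$ on their complement. Hence
\[
\mathcal C(y,y')\ll p^{5/2}+p^{-1}\Big|\sum f_1\Big|\,\Big|\sum f_2\Big|.
\]
If $y'\ne e$, the rational function in $f_2$ has a simple zero along $\eta(e)=0$. If $y'=e$, the one in $f_1$ has a simple pole along $e^*$. By Weil's bound one of the two sums is $O(p^{3/2})$, so every entry is $O(p^{5/2})$. With Step 2 this gives $\|\mathcal C\|\ll p^{5/2}$.

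\emph{Step 4: the corners when $ad\ne1$ and $(a,d)\ne(0,0)$.} For $y=y'=y_0$, the $\eta$-sum is $O(1)$ unless $v\in ee'$, so this corner is $O(p^2)$. The corner $(z,z')$ is dual to it.

For $(y_0,z')$, let $u_1$ and $u_2$ be the points where the lines $y_0v$ and $\eta$ meet $ee'$. Write $[\,,]$ for the determinant on $ee'$. The corner is $p-1$ times a unimodular constant times
\[
\sum_{u_1,u_2\in\mathbb P^1}\chi\left(\frac{[u_1,e][u_1,z'][u_2,e][u_2,z']}{[u_1,z][u_2,e'][u_1,u_2]}\right).
\]
If $e\ne z'$, put these points at $0$ and $\infty$. The sum becomes the triple multiplicative convolution of $\bar\chi(1-\cdot)$, which is $O(p)$ by Theorem \ref{app}. If $e=z'$, put this point at $\infty$. Then $z\ne e'$ because $(a,d)\ne(0,0)$, and we have a Jacobi sum in three characters, again $O(p)$. The corner $(z,y_0)$ is symmetric. So all corners are $O(p^2)$.

\emph{Step 5: the generic block in the same case.} The vectors $e,e',y_0$ form a basis, and we take $z=e'-ae$ and $z'=e-de'$. The generic block is a convolution operator on $T\cong\F_p^\times$. Put
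\[
y=z+y_0,\qquad y'=z'+sy_0,\qquad\kappa=\frac{d+s}{1+as}.
\]
In the basis $y,y',y_0$ we have $(1-ad)e=(d,1,-d-s)$ and $(1-ad)e'=(1,a,-1-as)$. In the notation of Step 2, this gives
\[
\alpha=1-d/\kappa,\qquad\alpha'=1-a\kappa,\qquad s=\kappa\alpha/\alpha'.
\]
Under the normalization $e^*(e)=1$, the argument of $\mathcal X$ has degree three in $e$. So the unimodular constant of Step 2 is $\chi(-\kappa^3)$. The eigenvalue at a character $\omega$ is therefore
\[
\chi(-1)\sum_\kappa\mathcal K(\alpha,\alpha')\,\omega(\alpha/\alpha')\,(\omega\chi^3)(\kappa)+O(p^2),
\]
and this is $O(p^2)$ by Theorem \ref{app}.
\end{proof}

Proposition \ref{local} follows for $n=1$, with a single $\theta$ and $\Psi_\theta=p\|\Phi\|$. There are four cells, in which the parameters not mentioned equal $1$:
\begin{itemize}
\item the cell with no conditions;
\item $r=w_1=p$, for $p\mid\bb$ or $p\mid\cc$;
\item $m_1=p$ and $w_1=p^{1/2}$, for the remaining cases of $p\mid\cc\bb$;
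\item the exceptional cell $\Delta\equiv\cc\bb\pmod{p^2}$, for $p\mid(a,d)$.
\end{itemize}

\section{The local operator at a prime power}
Let $n\ge2$ and $k=\lfloor n/2\rfloor$.

\subsection{Reduction to a counting problem}
The function $\psi_0(x)=\bar\chi(1+p^{n-k}x)$ is a primitive additive character modulo $p^k$. The abelian normal subgroup $1+p^{n-k}M_3$ of $G(\Z/Q)$ has the characters
\[
1+p^{n-k}X\mapsto\psi_0(\tr\tau X),\qquad\tau\in M_3(\Z/p^k).
\]
This gives decompositions $\Pi=\bigoplus\Pi_\tau$ and, in the same way, $\rho=\bigoplus\rho_\theta$ with $\theta\in M_2(\Z/p^k)$. By induction from the triangular group and \eqref{cond}, the $\tau$ and $\theta-1$ that occur are conjugate to strictly triangular matrices.

Let $\iota_\tau$ be the component of $\iota$ in $\Pi_\tau$. It factors through $\rho_\theta$, where $\theta$ is the upper left block of $\tau$. It vanishes unless $\tau$ and $\theta$ have characteristic polynomials $X^3$ and $(X-1)^2$. In that case we call $\tau$ \emph{adapted to $E$}. Cramer's rule then gives
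\begin{equation}\label{moments}
e^*\tau e=-2,\qquad e^*\tau^2e=1,\qquad\tau^3=0.
\end{equation}
So $(e^*\tau^{i+j}e)_{0\le i,j\le2}$ is invertible, and both $e$ and $e^*$ are cyclic. It follows that $H(\Z/p^k)$ acts simply transitively on the adapted $\tau$. One of them is
\[
\tau_0=\begin{pmatrix}1&1&0\\0&1&1\\-1&-3&-2\end{pmatrix}.
\]

By \eqref{HS} and equivariance, $\|\iota_\tau\|_{HS}^2=p^{n-4k}$. We claim that
\begin{equation}\label{iotatau}
\|\iota_\tau\|^2\ll p^{-2k}.
\end{equation}
This is clear unless $n$ is odd and $p>3$, which we call the \emph{odd case}. In that case the commutator of $1+p^kX$ and $1+p^kX'$ acts on $\Pi_\tau$ by a nontrivial character of
\[
B_\tau(X,X')=\tr\tau[X,X']\in\F_p.
\]
On $M_2(\F_p)$ this form has rank two, with radical $\mathfrak z=\langle1_2,\theta\rangle$. So every irreducible constituent of $\rho_\theta$ under $1+p^kM_2$ has dimension $p$. The conjugacy class of $\theta$ has $p^{2k}(1-p^{-2})$ elements, whence $\dim\rho_\theta\le p^2/(p-1)<2p$. Thus $\rho_\theta$ is irreducible and $\iota_\tau^*\iota_\tau$ is scalar on it. This proves \eqref{iotatau}. At most $p^{2k}$ adapted $\tau$ lie over one $\theta$, so part (i) of the proposition follows.

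We have
\[
\Phi(\gamma)=\sum_\tau\iota_{\gamma\tau\gamma^{-1}}^*\Pi(\gamma)\iota_\tau,
\]
summed over the $\tau$ adapted to both $E$ and $E'$. We claim that each term has norm $O(\varrho(\tau)/Q)$. Here $\varrho=1$ outside the odd case. In the odd case $\varrho=p^{1-R/2}$, where $R$ is the rank of $B_\tau$ on $\mathfrak z\times\mathfrak z'$ and $\mathfrak z'$ is defined from $E'$ as $\mathfrak z$ is from $E$.

To see this in the odd case, take unit vectors $v$ and $v'$ in the ranges of $\iota_\tau$ and $\Pi(\gamma)^{-1}\iota_{\gamma\tau\gamma^{-1}}$. They are eigenvectors of $1+p^k\mathfrak z$ and $1+p^k\mathfrak z'$ respectively. The second group moves $v$ to $p^R$ orthogonal vectors, and all of their inner products with $v'$ have the same modulus. Bessel's inequality gives $|\langle v,v'\rangle|\le p^{-R/2}$, as required.

By Cauchy's inequality, the bilinear bound in (iii) now holds with
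\[
\Psi_\theta(\gamma)=\sum\varrho(\tau),
\]
summed over the $\tau$ that lie over $\theta$ and are adapted to both $E$ and $E'$.

\subsection{Coordinates}
Conjugating by an element of $H(\Z_p)$ that depends only on $\theta$, we assume $\theta=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Then $\tau=h^{-1}\tau_0h$, where $h\in H(\Z/p^k)$ commutes with $\theta$ and $\tau_0$ is adapted to $E''=hE'h^{-1}$.

Any vector spanning the image of $E''$ is cyclic for $\tau_0$. After scaling it is $Pe$, for a unique $P=1+u\tau_0+(u-z)\tau_0^2$. By \eqref{moments}, the corresponding covector is $e^*P^{-1}$. Explicitly,
\begin{equation}\label{coords}
\begin{split}
e''&=(u-z,\ z,\ 1-u-z)^t,\\
e''^*&=(z+u^2,\ u+2z+2u^2,\ 1+u+u^2+z).
\end{split}
\end{equation}
Write these as $(\bb'',a'')$ and $(\cc'',d'')$, and put $z'=2z+u^2$. Then
\begin{equation}\label{inv}
4c_1''b_2''=z'^2-u^4,\qquad\cc''\bb''-c_1''b_2''=uz'.
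\end{equation}
The following quantities depend only on $E'$ and $\theta$:
\begin{gather*}
p^i=(u,z,p^k)=(\bb,p^k)=(\cc,p^k),\\
p^j=(z,u^2,p^k)=(b_2,c_1,p^k),\qquad\mathfrak g=(a,d,p^k).
\end{gather*}
They satisfy $i\le j\le2i$, and $\mathfrak g=1$ if $i>0$.

Modulo polynomials in $\tau$, the space $\mathfrak z$ is spanned by $E$ and $\tau E+E\tau$. Put $a_m=e^*\tau_0^me''$ and $d_m=e''^*\tau_0^me$, so that $a_1=u-2$, $d_1=-u-2$ and $a_2=d_2=1$. The matrix of $B_\tau$ on $\mathfrak z\times\mathfrak z'$ is
\[
\begin{pmatrix}d_1a_0-d_0a_1&d_2a_0-d_0a_2\\d_2a_0-d_0a_2&d_2a_1-d_1a_2\end{pmatrix}
=\begin{pmatrix}2u+2z'-u^3&-2u-z'\\-2u-z'&2u\end{pmatrix}.
\]
Its determinant is $-(z'^2+2u^4)$. Hence, in the odd case with $i=0$,
\begin{equation}\label{varrho}
\varrho\le p^{1/2},\quad\text{and }\varrho=1\text{ unless }p\mid z'^2+2u^4.
\end{equation}

We can now prove (ii). Let $\bb=0$. No $\tau$ occurs unless $p^k\mid\cc$. In view of (i), only the odd case with $\cc=p^k\cc_0$ and $p\nmid\cc_0$ remains. Modulo $H$ and scalars, $\gamma=1+p^kX$ with $X$ a unit multiple of $e\cc_0$. The values of $B_\tau(\cdot,e\cc_0)$ at $E$ and $\tau E+E\tau$ are $\cc_0\tau e$ and $\cc_0\tau^2e$. These are not both zero, since $e$ is cyclic and $\cc_0e=0$. So $\Pi(\gamma)$ changes the eigencharacter of $1+p^k\mathfrak z$ on the range of $\iota_\tau$, and $\Phi(\gamma)=0$. The case $\cc=0$ is the same, using that $e^*$ is cyclic.

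\subsection{The count}
\begin{lemma}\label{count}
Each pair $(u,z)$ comes from at most $\mathfrak gp^{3i}$ elements $h$. The pairs $(u,z)$ that occur can be sorted into types $\mu=0,\dots,k-j$, with the following properties.
\begin{itemize}
\item There are $O(p^{j-i+\lfloor\mu/2\rfloor})$ pairs of type $\mu$.
\item Type $\mu$ occurs only if $\Delta$ lies in one of $O(1)$ classes modulo $p^\mu$ determined by $\bb,\cc$.
\item If $i=\mu=0$, then $\varrho=1$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $h$ commutes with $\theta$ and $E''$. It multiplies $e''$ and $e''^*$ by a scalar $\lambda$ with $(\lambda-1)a''=(\lambda-1)d''=0$. So there are at most $\mathfrak g$ values of $\lambda$. The matrix $h-\lambda=s_0+s_1(\theta-1)$ kills $\bb''$ and $\cc''$, which gives four linear equations for $(s_0,s_1)$. Their $2\times2$ minors include
\[
(b_2'')^2=z^2,\qquad b_2''c_1'',\qquad b_1''c_1''-b_2''c_2''=u^3-3b_2''c_1''.
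\]
So there are at most $p^{3i}$ solutions. This proves the first assertion.

If $j=k$, then $z=0$, there are at most $p^{k-i}$ values of $u$, and we take $\mu=0$. Assume $j<k$. Lift everything to $\Z_p$, and write $u=p^iu_0$, $z'=p^jz_0$ and $c=p^{4i-2j}$. Both $\cc\bb$ and $c_1b_2$ are invariant under $h$. Therefore
\[
\Delta\cc''\bb''\equiv\cc\bb\pmod{p^{k+i}},\qquad\Delta c_1''b_2''\equiv c_1b_2\pmod{p^{k+j}}.
\]
Put $I=c_1b_2/p^{2j}$ and $J=(\cc\bb-c_1b_2)/p^{i+j}$. By \eqref{inv} these are integral, and
\begin{equation}\label{system}
u_0z_0\equiv J/\Delta,\qquad z_0^2-cu_0^4\equiv4I/\Delta\pmod{p^{k-j}}.
\end{equation}
Each solution modulo $p^{k-j}$ accounts for $O(p^{j-i})$ pairs $(u,z)$.

First suppose that $2\ord u>j+\ord2$. Then $\ord z_0=\ord2$, and the Jacobian $2z_0^2+4cu_0^4$ of \eqref{system} has valuation $3\ord2$. By Hensel's lemma and B\'ezout's theorem there are $O(1)$ such solutions. We give them type $0$.

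Otherwise $u_0$ is a unit and $c\in\{1,4\}$. The unit $y=u_0^2$ determines $(u_0,z_0)$ up to $O(1)$ choices. Modulo $p^{k-j}$ it is a root of
\[
P_0(y)=cy^3+\frac{4I}{\Delta}y-\frac{J^2}{\Delta^2},\qquad\text{and}\quad P_0'(y)\equiv z_0^2+2cu_0^4.
\]
We assign the type $\mu=\min(2\ord P_0'(y),k-j)$. If $\mu<k-j$, Hensel's lemma gives at most $3p^{\mu/2}$ roots of type $\mu$. In all cases
\begin{equation}\label{deriv}
3cy^2\equiv-4I/\Delta\pmod{p^{\lceil\mu/2\rceil}},
\end{equation}
and for $\mu=k-j$ this leaves $O(p^{\lfloor\mu/2\rfloor})$ units $y$.

If $cy^3+Ay+B=0$, then $4A^3+27cB^2=(3cy^2+A)^2(3cy^2+4A)$. A root of type $\mu$ therefore forces
\[
256I^3\Delta+27cJ^4\equiv0\pmod{p^\mu}.
\]
By \eqref{deriv} we have $(256I^3,p^\mu)\ll1$, so $\Delta$ lies in $O(1)$ classes. The last assertion follows from \eqref{varrho}.
\end{proof}

To complete the proof of (iii), we attach a cell to each $(i,j,\mathfrak g,\mu)$. It has $r=p^{2i}$ and $m_2=p^\mu$.

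\emph{The case $i=0$.} Equation \eqref{moments} for $E'$ gives $\cc(\theta+2)\bb\equiv0\pmod{\mathfrak g}$. Since $\det(\theta+2)=9$, this is a condition (C2) with $m_1=\mathfrak g$. Also $\mathfrak g$ divides $a''+d''=2+u^2$, which leaves $O(p^k/\mathfrak g)$ values of $u$. If $\mathfrak g>2$, then $\ord u\le\ord2$, and \eqref{system} leaves $O(1)$ values of $z$ for each $u$. So we may take
\[
w_1=\mathfrak g,\qquad w_2=\varrho_0\min(p^{\lfloor\mu/2\rfloor},p^k/\mathfrak g),
\]
where $\varrho_0=p^{1/2}$ in the odd case with $\mu\ge1$, and $\varrho_0=1$ otherwise. Then $w_1w_2\le Q^{1/2}$ and $w_2\le p^\mu$. Also $w_2\le Q^{3/10}$: this is clear for even $n$, and for odd $n$ we use $\lfloor k/2\rfloor+\frac12\le\frac3{10}(2k+1)$.

\emph{The case $i\ge1$.} Using $\varrho\le p^{n-2k}$, we take
\[
w_1=p^{2i+j+n-2k},\qquad w_2=p^{\lfloor\mu/2\rfloor}.
\]
Then $w_1w_2\le rp^{n-k}\le rQ^{2/3}$, and $w_2\le\min(m_2,Q^{1/4})$. If $j<2i$, then $w_1\le r^2$ and we take $m_1=1$. If $j=2i$, the directions of $\bb$ and $\cc$ are both fixed modulo $p$. We then take $m_1=p$, so that $w_1\le r^2m_1$.

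This proves Proposition \ref{local}.

\section{The generic terms}
Let $\Omega_1$ be the part of $\Omega$ with $\bb,\cc\ne0$.
\begin{lemma}\label{generic}
We have $\Omega_1\lesssim L^6/q^2$.
\end{lemma}
\begin{proof}
The bound in Proposition \ref{local}(iii) says that $Q\Phi(\gamma)=\Psi(\gamma^{-1})^{1/2}B\,\Psi(\gamma)^{1/2}$ with $\|B\|\ll1$, where $\Psi$ acts on $\rho_\theta$ by $\Psi_\theta$. In this form it passes to the tensor product over $p\mid q$.

Insert it in \eqref{term} and use the inequality of the arithmetic and geometric means. The two resulting terms are exchanged by $\gamma\mapsto\gamma^{-1}$. In the one that contains $\phi(h_2)$, unfold the $h_1$-integral against $H(\Z)\gamma$; the unfolded integral is $O(1)$. We obtain
\[
\Omega_1\lesssim q^{-2}\int\sum_\theta\|\phi(h)_\theta\|^2\sum_{E'}\mathfrak w(\Delta)\Psi_\theta(E')\,dh,
\]
with $E'$ subject to \eqref{sizes}. By \eqref{mass}, it suffices to show that the innermost sum is $\lesssim L^6Y^{1+\epsilon}$.

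Fix $A$ and $D$, and put $X=AD$. Choose one cell for each $p\mid q$; there are $\lesssim1$ such choices. Let $r,m_1,m_2,w_1,w_2$ now denote the products over $p$. Since $ad=\Delta-\cc\bb\ne0$, a triple $(\bb,\cc,\Delta)$ determines $(a,d)$ up to $\lesssim1$ choices.

The vectors $\bb$ and $\cc$ lie in ellipses of areas $\asymp A^2N$ and $\asymp D^2/N$. Fix $\beta_1=\gcd(\bb)$ and $\beta_2=\gcd(\cc)$. The primitive parts then lie in ellipses whose areas we call $S_1\ge S_2$, with $S_1S_2\asymp(X/\beta_1\beta_2)^2$. There are no such pairs unless $S_2\gg1/Y$.

A sublattice of $\Z^2$ of index $m$ contains $O(1+S/m)$ primitive vectors of $\Z^2$ in a centred ellipse of area $S$. So the number of pairs satisfying (C2) is
\[
\lesssim(1+S_2)\left(1+\frac{S_1}{m_1}\right)\ll Y\left(\frac{S_1S_2}{m_1}+\sqrt{S_1S_2}\right).
\]
Summing over $r\mid\beta_1\beta_2\ll XY$, we find that the number $\mathcal N$ of pairs $(\bb,\cc)$ satisfies
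\begin{equation}\label{pairs}
\mathcal N\lesssim Y^{1+\epsilon}\left(\frac{X^2}{r^2m_1}+\frac Xr\right).
\end{equation}

Let $g_0$ be the product of the primes at which the exceptional cell was chosen. We may assume $g_0\ll\min(A,D)$, and we have
\begin{equation}\label{g0}
w_2\le g_0^{1/5}L^{9/10},\qquad w_2/m_2\le g_0^{-3/2}.
\end{equation}

Suppose that $X\le L$. Then $g_0\ll1$, and \eqref{cell} and \eqref{pairs} give
\[
w_1w_2\mathcal N\lesssim Y^{1+\epsilon}(X^2L+XL^2)\ll Y^{1+\epsilon}XL^2.
\]
Together with \eqref{weights}, this is enough.

Suppose that $X=L^2$. Then $w_1\mathcal N\lesssim L^4Y^{1+\epsilon}$, so it remains to prove that for any class $\Delta_0$
\[
w_2\sum_{ll'\equiv\Delta_0\ (m_2)}|\lambda_\pi(l)\lambda_\pi(l')|\ll L^2.
\]
If $g_0\le L^{1/2}$, then $w_2\le\min(L,m_2)$. We bound the summand by $|\lambda_\pi(l)|^2+|\lambda_\pi(l')|^2$ and use \eqref{pnt}. This gives $w_2L(1+L/m_2)\ll L^2$.

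If $g_0>L^{1/2}$, we use $\lambda_\pi(l)\ll L^{5/14}$ and \eqref{g0} instead. This gives
\[
w_2L^{5/7}\left(1+\frac{L^2}{m_2}\right)\ll L^{11/10+5/7}+L^{2+5/7-3/4}\ll L^2.\qedhere
\]
\end{proof}

\section{The special cases}
\subsection{Exactly one of $\bb,\cc$ is zero}
Call this part $\Omega_2$. Say $\bb=0$, so that $a=\pm1$, $d=\pm\Delta$ and $X=D\le L$. Since $N\ge1/L$, the vector $\cc$ lies in an ellipse of area $O(X^2L)$. This ellipse contains $O(YX^2L/m^2)$ nonzero vectors divisible by $m$. By Proposition \ref{local}(ii) and \eqref{weights},
\[
\sum_{E'}\mathfrak w(\Delta)\|\Phi\|\lesssim\frac{L^4}X\cdot\frac{YX^2L}q\le\frac{YL^6}q.
\]
The case $\cc=0$ is the same, using $N\le L$. Unfolding as before and applying \eqref{term} and \eqref{mass}, we get $\Omega_2\lesssim L^6/q^2$.

\subsection{$\bb=\cc=0$}
Call this part $\Omega_3$. Here $\gamma=\diag(\gamma_0,z)$ with $|z|\asymp1$. By Proposition \ref{local}(i), each coset $H(\Z)\gamma$ contributes $\lesssim1/q$, apart from the amplifier weight. By Lemma \ref{param} and \eqref{pnt}, the terms with $l=l'$ therefore give $\lesssim L^3/q$.

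Let $l\ne l'$. Then $|z|=l/l'$ or $|z|=1$. In the first case $\gamma_0\in H(\Z)$, and the total is $\lesssim L^2/q$. In the second case $\gamma$ runs over $\pm H(\Q)$, and we unfold to
\[
\sum_\pm\int_{[H]}\int_{H(\mathbb A)}F_N(h_1)\overline{F_N(h_1h)}\,\mathbf k(\pm\xi^{-1}h\xi)\,dh\,dh_1.
\]
The integrals over $H(\Q_l)$ and $H(\Q_{l'})$ apply Hecke operators to $F$, and $|\det|$ is constant on their supports. They give a factor $O(L|\lambda_\sigma(l)\lambda_\sigma(l')|)$. What remains is $\lesssim1/q$, as for a single coset. By Cauchy's inequality and \eqref{pnt}, these terms contribute
\[
\lesssim\frac Lq\Big(\sum_l|\lambda_\pi(l)\lambda_\sigma(l)|\Big)^2\ll\frac{L^3}q.
\]
Thus $\Omega_3\lesssim L^3/q$.

\section{Conclusion with $L=q^{1/3}$}
We have shown that $\Omega\lesssim L^3/q+L^6/q^2\ll1$. By \eqref{cauchy}, $S(N)\lesssim q^{-7/6}$ for $1/L\le N\le L$. Both terms in Lemma \ref{afe} are then $\lesssim q^{4/3}$, and Theorem \ref{main} follows.

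For Theorem \ref{second}, condition \eqref{cond} holds as it stands, and the archimedean data depend only on $\pi$ and $k_0$. By Deligne's bound, the convexity estimate and \eqref{pnt} are uniform in $f$. The only other input that depends on $f$ is \eqref{mass}.

To prove it, bound $Y^{1+\epsilon}$ by the spherical Eisenstein series at $1+\epsilon$ and unfold. The places not dividing $q$ give $O_{k_0,\epsilon}(1)$, again by Deligne's bound. A prime $p\mid q$ gives
\[
\int_{H(\Z_p)}\int_{\Q_p^\times}|W'(\diag(x,1)gt)|^2|x|^\epsilon\,d^\times x\,dg.
\]
The vector $\sigma(gt)W'$ is fixed by $U(Q\Z_p)$, so the integrand is supported on $|x|\le Q$. The integral is therefore at most $Q^\epsilon\|W'\|^2\ll Q^\epsilon$. So \eqref{mass} holds uniformly, and Theorem \ref{second} follows.

\appendix
\section{A character sum bound}
Let $\chi$ be a nontrivial character of $\F_p^\times$, and let $\mathcal K$ be as in \eqref{K}. Part (i) below is essentially Sawin's estimate in \cite{Sh}. Part (ii) saves a further square root.

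\begin{theorem}\label{app}
\textup{(i)} We have $\mathcal K(\alpha,\alpha')\ll p^{3/2}$ for $\alpha\alpha'\ne0$. The triple multiplicative convolution of $\bar\chi(1-\cdot)$ is $O(p)$.

\textup{(ii)} Let $ad\ne1$ and $(a,d)\ne(0,0)$. For all characters $\omega,\omega'$,
\[
\sum_{\kappa\ne0,d,\ a\kappa\ne1}\mathcal K(1-d/\kappa,1-a\kappa)\,\omega\left(\frac{1-d/\kappa}{1-a\kappa}\right)\omega'(\kappa)\ll p^2.
\]
\end{theorem}

We use the following facts from \cite[Theorem 8.4.2]{Ka1}. Two disjoint lists of $m$ characters $(\chi_i;\chi_i')$ define a geometrically irreducible hypergeometric sheaf of rank $m$ on $\mathbb G_m$. It is tame and pure, and we normalize it to weight zero. It is lisse away from $1$, where its monodromy is a pseudo-reflection. The characters in its monodromy at $0$ are the $\chi_i$. Up to a unimodular constant, its trace function has Mellin transform
\[
p^{1/2-m}\prod_ig(\mu\chi_i)\overline{g(\mu\chi_i')},
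\]
where $g$ denotes the Gauss sum. By Deligne \cite{De}, the trace functions of two non-isomorphic geometrically irreducible sheaves of weight zero and bounded conductor have correlation $O(p^{1/2})$.

\begin{proof}
\emph{Step 1: correlations.} The Mellin transform of $\mathcal F$ is the squared Jacobi sum $J(\mu,\chi)^2$. So $p^{-1/2}\mathcal F$ is a unimodular constant times the trace function of type $(1,1;\chi,\chi)$, up to $O(p^{-1/2})$. In the same way the triple convolution has type $(1,1,1;\bar\chi,\bar\chi,\bar\chi)$ and is $O(p)$.

For characters $\omega,\eta$ put
\[
\mathcal F_{\omega,\eta}(t)=\sum_{\alpha\ne0,1}\omega(\alpha)\eta(1-\alpha)\mathcal F(\alpha t).
\]
Its Mellin transform is $J(\mu,\chi)^2J(\omega\bar\mu,\eta)$. If $\eta\ne1$, then $p^{-1}\mathcal F_{\omega,\eta}$ has, in the same sense, the type
\[
(1,1,\overline{\omega\eta};\ \chi,\chi,\bar\omega),
\]
with common characters cancelled. Indeed the two Mellin transforms agree for all but $O(1)$ characters $\mu$, and these change the function by $O(p^{-1/2})$. After cancellation the first list never contains $\chi$, and the rank is at least two if $\eta\ne\bar\chi$. If $\eta=1$, then $\mathcal F_{\omega,1}(t)=J(\omega,\chi)^2\bar\omega(t)-\mathcal F(t)$, which has rank one up to the same error.

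Let each of $h_1,h_2$ be one of the functions $p^{-1/2}\mathcal F(\alpha t)$ or $p^{-1}\mathcal F_{\omega,\eta}(t)$. If at least one of them has rank $\ge2$, then
\begin{equation}\label{corr}
\sum_{t\ne0,1}\bar\chi(t)h_1(t)\,\overline{\bar\chi(1-t)h_2(1-t)}\ll p^{1/2}.
\end{equation}
To see this, note that isomorphic sheaves would have the same rank $\ge2$. At $t=0$ the first has no inertia invariants, because $\chi$ is not in its first list. The second has invariants there, because it is lisse or has a pseudo-reflection. So they are not isomorphic.

The bound \eqref{corr} gives (i), and it gives (ii) when $ad=0$. It holds over every finite field.

\emph{Step 2: a mean square.} Let $x=ad\ne0,1$. Up to a unimodular constant, the sum in (ii) is
\[
\Sigma(x)=\sum_{\substack{\alpha\alpha'\ne0\\(1-\alpha)(1-\alpha')=x}}\mathcal K(\alpha,\alpha')\,\omega(\alpha/\alpha')\,\omega'(1-\alpha').
\]
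This defines $\Sigma$ on all of $\F_p^\times$. Its Mellin transform at $\eta$ is $p^2$ times the sum \eqref{corr} formed with $\mathcal F_{\omega,\eta}$ and $\mathcal F_{\omega,\overline{\eta\omega'}}$. So it is $O(p^{5/2})$ for $\eta\ne1,\bar\chi$, and $O(p^3)$ for these two characters. We apply Parseval's identity over $\F_{p^m}$, with all characters composed with the norm. This gives
\begin{equation}\label{ms}
\sum_{x\in\F_{p^m}^\times}|\Sigma_m(x)|^2\ll p^{5m}\qquad(m\ge1).
\end{equation}

\emph{Step 3: lisse sheaves.} Open $\mathcal K$ with the variables $t,A_1,A_2$ of Section 5, and consider the points
\[
0,\ 1,\ \infty,\ \frac1\alpha,\ 1-\frac1{\alpha'},\ t,\ \frac1{A_1},\ 1-\frac1{A_2}
\]
of $\mathbb P^1$. The summand is a product of characters of differences of these points. Moreover $x$ is a cross-ratio of $0$, $1$, $1/\alpha$ and $1-1/\alpha'$.

Split the sum according to which points coincide. For $x\ne0,1$, each part is the sum of a product of Kummer sheaves over a fibre of a forgetful map $M_{0,j}\to M_{0,4}$, with $5\le j\le8$. Over $M_{0,4}=\mathbb P^1\setminus\{0,1,\infty\}$, the compactification $\overline M_{0,j}$ is smooth and proper, and its boundary has relative normal crossings. Kummer sheaves are tame, so their higher direct images with compact support are lisse \cite[Th.\ finitude, Appendice]{SGA}. These images have bounded total rank \cite[Theorem 12]{Ka2}. They are filtered by pure lisse sheaves of integer weight \cite[3.3.1, 3.4.1]{De}.

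Hence, on $M_{0,4}$, the functions $\Sigma_m$ are the trace functions of $\sum n_i\mathcal G_i$. Here the $\mathcal G_i$ are distinct irreducible pure lisse sheaves, the $n_i$ are nonzero integers, and $\sum|n_i|\operatorname{rank}\mathcal G_i\ll1$.

Let $w$ be the largest weight that occurs. For $\mathcal G_i,\mathcal G_j$ of weight $w$, the correlation over $\F_{p^m}$, divided by $p^{m(w+1)}$, is a sum of $m$th powers of unimodular numbers plus $o(1)$. These numbers are the Frobenius eigenvalues on the space of geometric homomorphisms between the two sheaves. By Schur's lemma, the mean of this sum over $m$ is $1$ if $i=j$ and $0$ otherwise. Thus
\[
p^{-m(w+1)}\sum_{x\ne0,1}|\Sigma_m(x)|^2
\]
has positive mean over $m$, and \eqref{ms} forces $w\le4$. Therefore $\Sigma(x)\ll p^2$ for every $x\ne0,1$.
\end{proof}

\end{document}
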